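\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,esint}
\usepackage[colorlinks,citecolor=red]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\rn}{{\mathbb R^n}}
\newcommand{\ree}{{\mathbb R^{n+1}}}
\newcommand{\reu}{{\mathbb R^{n+1}_+}}
\newcommand{\N}{\widetilde N}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
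\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\Sq}{\mathcal S}
\newcommand{\Nd}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\bM}{\mathbf M}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}

\begin{document}

\title[Dirichlet--Regularity duality]{The duality of the Dirichlet and Regularity problems for $t$-independent elliptic systems in the full range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a divergence form system in the upper half-space whose coefficients are complex, bounded, measurable and independent of the transversal variable, and satisfy G\aa rding's inequality. We prove that for every $1<p<\infty$ the Regularity problem for $L$ is solvable in $L^p$ if and only if the Dirichlet problem for $L^*$ is solvable in $L^{p'}$. Both properties are equivalent to well-posedness, and to a one-sided Rellich inequality. No square function estimates and no De Giorgi--Nash--Moser bounds are assumed.

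We also prove that the square function of an arbitrary solution is controlled in $L^p$, $0<p<\infty$, by its non-tangential maximal function. This answers a question of Auscher and Egert.
\end{abstract}

\maketitle

\section{Introduction}

Let $n,m\ge1$ and write $X=(x,t)\in\rn\times\RR$. The subject of this paper is the system
$$Lu:=-\dv A(x)\nabla u=0\quad\text{in }\reu=\{t>0\},$$
understood in the weak sense for $u\in W^{1,2}_{loc}(\reu;\CC^m)$. The gradient takes values in $V:=\CC^{m\times(n+1)}$, and $A(x)$ is a linear map of $V$, measurable in $x$ and independent of $t$. Our only hypothesis is that for some $0<\lambda\le1$
\begin{equation}\label{ell}
\|A\|_\infty\le\lambda^{-1},\qquad
\re\iint_\ree A\nabla\varphi\cdot\ov{\nabla\varphi}\ \ge\ \lambda\iint_\ree|\nabla\varphi|^2
\end{equation}
for all $\varphi\in C_0^\infty(\ree;\CC^m)$. The adjoint $L^*=-\dv A^*\nabla$ satisfies the same condition.

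Let $\dot W^{1,2}_0$ be the completion of $C_0^\infty(\reu)$ in the norm $\|\nabla\cdot\|_2$. By Hardy's inequality its elements are functions $v$ with $v/t\in L^2(\reu)$. Given $f\in C_0^\infty(\rn)$ and an extension $F\in C_0^\infty(\ree)$, the Lax--Milgram lemma provides exactly one solution in $F+\dot W^{1,2}_0$. We call it the \emph{weak solution} with datum $f$ and denote it by $Pf$. The weak solution for $L^*$ is $P_*f$.

Set $\Delta(x,r)=x+(-r,r)^n$ and $W(x,t)=\Delta(x,t)\times(t/2,3t/2)$. The Whitney averages, the non-tangential maximal function and the square function of $F$ are
\begin{gather*}
[F](x,t)=\Big(\fint_{W(x,t)}|F|^2\Big)^{1/2},\qquad \N F(x)=\sup_{t>0}\,[F](x,t),\\
\A F(x)=\Big(\iint_{|y-x|<t}|F(y,t)|^2\,\frac{dy\,dt}{t^{n+1}}\Big)^{1/2}.
\end{gather*}
For $1<p<\infty$, the Dirichlet problem $(D_p)$, respectively the Regularity problem $(R_p)$, is called \emph{solvable} for $L$ if for all $f\in C_0^\infty(\rn)$ the function $u=Pf$ obeys
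\begin{equation}\label{est}
\|\N u\|_p\le C\|f\|_p,\qquad\text{respectively}\qquad\|\N(\nabla u)\|_p\le C\|\nabla f\|_p.
\end{equation}
The problem $(D_p)$ is called \emph{well-posed} if for each $f\in L^p$ there is a unique solution with $\N u\in L^p$ and
\begin{equation}\label{bv}
\lim_{t\to0}\,[u-f(x)](x,t)=0\quad\text{for a.e. }x\in\rn,
\end{equation}
and if this solution obeys \eqref{est} and equals $Pf$ when $f\in C_0^\infty$. Well-posedness of $(R_p)$ is defined in the same way, with $f\in W^{1,p}_{loc}$, $\nabla f\in L^p$ and $\N(\nabla u)\in L^p$. The conormal derivative $\partial_\nu u$ is taken in the variational sense, recalled in Section~\ref{sPrelim}.

Our main result is the following.

\begin{theorem}\label{main}
Let $L$ satisfy \eqref{ell}, let $1<p<\infty$, and let $\frac1p+\frac1{p'}=1$. These six assertions are equivalent in $\reu$.
\begin{enumerate}[(a)]
\item $(D_{p'})$ is solvable for $L^*$.
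\item $\|\A(t\nabla P_*g)\|_{p'}\le C\|g\|_{p'}$ for all $g\in C_0^\infty(\rn)$.
\item $\|\partial_\nu Pf\|_p\le C\|\nabla f\|_p$ for all $f\in C_0^\infty(\rn)$.
\item $(R_p)$ is solvable for $L$.
\item $(D_{p'})$ is well-posed for $L^*$.
\item $(R_p)$ is well-posed for $L$.
\end{enumerate}
The constants in these assertions depend only on one another and on $n,m,\lambda,p$.
\end{theorem}

The passage from (a) to (b) comes from an estimate which has nothing to do with solvability.

\begin{theorem}\label{SN}
Let $L$ satisfy \eqref{ell}. For every solution of $Lu=0$ in $\reu$ and every $0<p<\infty$,
$$\|\A(t\nabla u)\|_p\le C(n,m,\lambda,p)\,\|\N u\|_p.$$
Moreover, if $\N u\in L^\infty$, then $t|\nabla u|^2\,dx\,dt$ is a Carleson measure of norm at most $C\|\N u\|_\infty^2$.
\end{theorem}

Theorem~\ref{main} should be compared with the theorem of Hofmann, Kenig, Mayboroda and Pipher \cite[Theorem 1.11]{HKMP2}. They treat scalar equations with $n\ge2$, assume the De Giorgi--Nash--Moser bounds for $L$ and $L^*$, and take $1<p<2+\eps$. They show that (a) \emph{and} (b) together are equivalent to (d), and that when these hold in both half-spaces the solutions are single layer potentials. In their setting we obtain the following.

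\begin{corollary}\label{cor}
Under the hypotheses of \cite[Theorem 1.11]{HKMP2}, the square function bound may be deleted from assertion (a) of that theorem. Thus, for $1<p<2+\eps$, the non-tangential estimate for $(D_{p'})$ for $L^*$ in both half-spaces suffices for the compatible invertibility of the single layer potential of $L$ from $L^p$ to $\dot W^{1,p}$, and for the resulting representations of solutions.
\end{corollary}

We now describe the earlier work. The duality between the two problems originates with Verchota \cite{V}, for the Laplacian on Lipschitz domains. Kenig and Pipher \cite{KP} proved that $(R_p)$ implies $(D_{p'})$ for real equations, and Shen \cite{S} found a partial converse. Constant coefficient systems on Lipschitz domains were treated in \cite{KiS}, and real non-symmetric equations in the plane in \cite{KR}.

After \cite{HKMP2}, the strongest results for general $t$-independent systems have come from the first order method, under an accretivity condition on curl-free fields that is more restrictive than \eqref{ell}. Building on \cite{AM1,AS}, Auscher and Mourgoglou \cite{AM2} dispensed with the De Giorgi--Nash--Moser bounds. They proved that $(R_p)$ is dual to the Dirichlet problem \emph{posed with the square function}, for $p$ in an interval around $2$ on which certain Hardy spaces adapted to $L$ coincide with the classical ones. On the same interval, Auscher and Egert \cite{AE1} proved that (f) implies (e). In \cite[Section 2.3]{AE1} they asked about the converse, and noted that the comparison in Theorem~\ref{SN} was unknown for complex equations and for systems. For real equations that comparison is the theorem of \cite{HKMP1}; see also \cite{DJK}, and \cite{DHM} for a class of systems with a Carleson condition on the coefficients. For systems in block form, the monograph \cite{AE2} solves both problems beyond the first order interval. Theorem~\ref{main} removes the square function hypothesis and every restriction on $p$.

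Two known counterexamples delimit the statement. First, it matters that $\N$ is built on $L^2$ averages. With $L^{p'}$ averages in the Dirichlet problem, Mayboroda \cite{M} showed that $(R_p)$ does not imply $(D_{p'})$. Second, the inequality opposite to (c) cannot be added to the list: Mourgoglou \cite{Mo} has shown that it may fail for all $p$, even for real coefficients for which $L=-\Delta$.

The main new tool is Proposition~\ref{hom}. It says that, as far as solutions can tell, $A$ is close to a constant matrix at each location and scale, with an error satisfying a Carleson condition. We borrow its mechanism from quantitative stochastic homogenization. Subadditive energies, the control of the homogenization error by their additivity defects, and the multiscale Poincar\'e inequality are due to Armstrong and Smart \cite{ArS} and to Armstrong, Kuusi and Mourrat \cite{AKM}. Here there is no randomness, and the packing of dyadic cubes takes the place of stationarity. Sections~\ref{sRel}--\ref{sSq} use this to prove Theorem~\ref{SN} and (b)$\Rightarrow$(c). Section~\ref{sNT} shows that (c) implies both non-tangential estimates. There, analyticity in $t$ substitutes for the comparison between the Green function and harmonic measure \cite{CFMS}, and the self-improvement of the exponent is in the spirit of \cite{KP,S}. Section~\ref{sWP} deals with well-posedness.

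\section{Preliminaries}\label{sPrelim}

Implicit constants depend on $n,m,\lambda$ and on the exponents involved. The class \eqref{ell} is invariant under translations and dilations, and we use this freely to normalize. We write $T(x,r)=\Delta(x,r)\times(0,r)$, $\Delta_r=\Delta(0,r)$ and $T_r=T(0,r)$. The Hardy--Littlewood maximal operator is $M$.

If $u$ is a solution, $\chi$ is real and Lipschitz, and $\chi u$, $\chi^2u$ are admissible test functions, then \eqref{ell} yields Caccioppoli's inequality
\begin{equation}\label{cacc}
\|\nabla(\chi u)\|_2\lesssim\|u\nabla\chi\|_2.
\end{equation}
This applies in the interior, and also up to any part of the boundary where $u$ vanishes.

For a solution $u\in W^{1,2}(\Omega\times(0,\tau))$ and $g\in C_0^\infty(\Omega)$ we put
$$\langle\partial_\nu u,g\rangle=\iint A\nabla u\cdot\ov{\nabla\Phi},$$
where $\Phi$ is any $W^{1,2}$ extension of $g$ vanishing near the top and the sides of the cylinder. For solutions of $L^*$ we use $A^*$, with the same notation. Then
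\begin{equation}\label{green}
\langle\partial_\nu Pf,g\rangle=\iint_\reu A\nabla Pf\cdot\ov{\nabla P_*g}=\ov{\langle\partial_\nu P_*g,f\rangle}.
\end{equation}
Choosing $\Phi=g(x)\chi(t/\eps)$, with $\chi=1$ on $[0,3/4]$ and $\chi=0$ on $[5/4,\infty)$, we also see that
\begin{equation}\label{triv}
|\langle\partial_\nu u,g\rangle|\lesssim\liminf_{\eps\to0}\int_\rn[\nabla u](x,\eps)\sup_{\Delta(x,\eps)}|g|\,dx.
\end{equation}

Let $\D$ be the family of dyadic cubes of $\rn$. For $Q\in\D$ let $W_Q=Q\times(\ell(Q)/2,\ell(Q)]$, and for $j=1,2,3$ let $W_Q^j$ be the open $j\ell(Q)/16$-neighborhood of $W_Q$ in the maximum norm. We call $Q$ and $Q'$ \emph{adjacent} if $W_Q^2$ meets $W_{Q'}^2$. In that case their closures meet, and their sides differ by a factor of at most $2$. Fix a smooth partition of unity $\phi_Q\ge0$ on $\reu$ with $\supp\phi_Q\subset W_Q^1$ and $|\nabla\phi_Q|\lesssim1/\ell(Q)$. Set
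$$\beta_Q(u)=\ell(Q)\Big(\fint_{W_Q^2}|\nabla u|^2\Big)^{1/2},\qquad m_Q(u)=\Big(\fint_{W_Q^3}|u|^2\Big)^{1/2}.$$
For solutions, $\beta_Q(u)\lesssim m_Q(u)$.

For a non-negative sequence $b=(b_Q)$ let $\Sq b=(\sum b_Q^21_Q)^{1/2}$ and $\Nd b=\sup b_Q1_Q$. A subscript $Q_0$ restricts the sum or supremum to $Q\subset Q_0$. The usual change of aperture arguments (see \cite{CMS}) give, for $0<p<\infty$,
\begin{equation}\label{aper}
\|\Sq\beta(u)\|_p\approx\|\A(t\nabla u)\|_p,\qquad\|\Nd m(u)\|_p\approx\|\N u\|_p.
\end{equation}
We call $(\alpha_Q)$ a \emph{Carleson sequence} if $\sum_{Q\subset R}\alpha_Q^2|Q|\lesssim|R|$ for all $R\in\D$. The following is a classical good-$\lambda$ argument.

\begin{lemma}\label{gl}
Let $a,b$ be non-negative sequences. For $R\in\D$ and $\tau>0$, let $\T(R,\tau)$ consist of the cubes $Q\subset R$ such that $a_{Q'}\le\tau$ whenever $Q\subset Q'\subset R$. Suppose that, for all $R$ and $\tau$,
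\begin{equation}\label{tree}
\sum_{Q\in\T(R,\tau)}b_Q^2|Q|\lesssim\tau^2|R|.
\end{equation}
Then $\|\Sq_{Q_0}b\|_p\lesssim\|\Nd_{Q_0}a\|_p$ for all $Q_0\in\D$, and $\|\Sq b\|_p\lesssim\|\Nd a\|_p$, for $0<p<\infty$. In particular, $\|\Sq(\alpha a)\|_p\lesssim\|\Nd a\|_p$ for every Carleson sequence $\alpha$.
\end{lemma}

\begin{proof}
We may assume that finitely many $b_Q$ are non-zero. The set $\{\Sq_{Q_0}b>\tau\}$ is the union of the maximal cubes $R$ with $\sum_{R\subset Q\subset Q_0}b_Q^2>\tau^2$. If $x\in R$, $\Sq_{Q_0}b(x)>2\tau$ and $\Nd_{Q_0}a(x)\le\gamma\tau$, then $\sum_{Q\in\T(R,\gamma\tau)}b_Q^21_Q(x)>3\tau^2$. By \eqref{tree} such $x$ fill a set of measure $\lesssim\gamma^2|R|$. Sum over $R$, take $\gamma$ small, and integrate in $\tau$. The global bound follows by summing over the cubes $Q_0$ of one generation and letting their size grow.
\end{proof}

\section{Boundary estimate: the one-sided Rellich inequality}\label{sRel}

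The next estimate says that the gradient of a solution is almost orthogonal to slowly varying fields. We state it for general functions so that it can later be applied after a cut-off. For $v\in W^{1,2}_{loc}(\reu)$, let $\B(v)$ be the family of those $Q\in\D$ for which $v$ is not a solution in $W_Q^2$.

\begin{proposition}[Main estimate]\label{key}
There is a Carleson sequence $\alpha$, depending on $A$, with the following property. Let $v\in W^{1,2}_{loc}(\reu)$ and put $\tilde\alpha_Q=\alpha_Q+1_{\B(v)}(Q)$. Then for all $H\in C_0^\infty(\reu;V)$,
\begin{equation}\label{keyeq}
\Big|\iint\nabla v\cdot\ov H\Big|+\Big|\iint A\nabla v\cdot\ov H\Big|
\lesssim\sum_{Q\in\D}|Q|\,\beta_Q(v)\,\sup_{W_Q^1}\big(\tilde\alpha_Q|H|+t|\nabla H|\big).
\end{equation}
\end{proposition}

We postpone the proof to Section~\ref{sKey} and first draw the consequence on the boundary.

\begin{theorem}\label{rel}
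Let $1<p<\infty$, let $g\in C_0^\infty(\rn)$ and $w=P_*g$. Let $\mathcal F$ be the family of $Q\in\D$ such that $W_Q^1$ meets $T_2$. Then for $f\in C_0^\infty(\Delta_1)$,
\begin{equation}\label{locrel}
|\langle\partial_\nu w,f\rangle|\lesssim\|\nabla f\|_p\,\big\|\Sq\big(\beta(w)1_{\mathcal F}\big)\big\|_{p'}.
\end{equation}
Consequently, (b) implies (c) in Theorem~\ref{main}.
\end{theorem}

\begin{proof}
Take $\rho\in C_0^\infty(\Delta_1)$ with $\int\rho=1$, and a smooth $\chi$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Let $F(x,t)=\chi(t)\,\rho_t*f(x)$. Put $a_Q=\sup_{W_Q^1}|\nabla F|$ and $c_Q=\sup_{W_Q^1}t|\nabla^2F|$. Both vanish unless $Q\in\mathcal F$.

We have $\nabla(\rho_t*f)=k_t*\nabla f$ and $t\nabla^2(\rho_t*f)=\psi_t*\nabla f$, where $k,\psi\in C_0^\infty$ and $\int\psi=0$. The terms in which $\chi$ is differentiated live in $1/2\le t\le1$, and are bounded by $C\|f\|_1\lesssim\|\nabla f\|_p$. The maximal theorem and Littlewood--Paley theory therefore give
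$$\|\Nd a\|_p+\|\Sq c\|_p\lesssim\|\nabla f\|_p.$$

Apply \eqref{keyeq} for $L^*$ to $v=w$ and $H=(1-\chi(t/\eps))\nabla F$. The derivative of the cut-off contributes at most $C\eps^{1/2}\|\nabla w\|_2\|\nabla F\|_\infty$. Letting $\eps\to0$, we get
$$|\langle\partial_\nu w,f\rangle|\lesssim\sum_{Q\in\mathcal F}|Q|\beta_Q(w)(\alpha_Qa_Q+c_Q)\le\int_\rn\Sq\big(\beta(w)1_{\mathcal F}\big)\,\big(\Sq(\alpha a)+\Sq c\big).$$
Now \eqref{locrel} follows from H\"older's inequality and Lemma~\ref{gl}.

After a dilation, \eqref{locrel}, \eqref{green} and \eqref{aper} give
$$|\langle\partial_\nu Pf,g\rangle|\lesssim\|\nabla f\|_p\|\A(t\nabla P_*g)\|_{p'}$$
for all $f,g\in C_0^\infty(\rn)$. Hence (b) implies (c).
\end{proof}

\section{Proof of the main estimate}\label{sKey}

\begin{proposition}\label{hom}
There are a Carleson sequence $\alpha$ and constant matrices $A_Q$, $Q\in\D$, such that the following hold, with $\ell=\ell(Q)$.
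\begin{enumerate}[(i)]
\item Let $0<\delta\le1$ and $\varphi\in C_0^1(5Q\times(0,5\ell))$. Let $O$ be the $\delta\ell$-neighborhood of $\supp\varphi$, and let $v\in W^{1,2}(O)$ be a solution in $O$. Then
$$\Big|\iint\varphi\,(A-A_Q)\nabla v\Big|\le C_\delta\,\alpha_Q\,\ell^{\frac{n+1}2}\big(\|\varphi\|_\infty+\ell\|\nabla\varphi\|_\infty\big)\|\nabla v\|_{L^2(O)}.$$
\item $|A_Q-A_{Q'}|\lesssim\alpha_Q$ if $Q$ and $Q'$ are adjacent.
\item $|A_Q|\lesssim1$, and $\re A_Q(a\otimes\omega)\cdot\ov{a\otimes\omega}\ge\frac\lambda2|a|^2|\omega|^2$ for $a\in\CC^m$, $\omega\in\ree$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: projections onto solutions.} Let $\square\subset\ree$ be a cube, and write $\|F\|_\square^2=\fint_\square|F|^2$. The gradients of $W^{1,2}(\square)$ solutions form a closed subspace $\mathcal H(\square)$ of $L^2(\square;V)$. For $Z=(\xi,\zeta)\in V\times V$, let $G_Z=\xi+A^*\zeta$, and let $r_\square Z$ be the orthogonal projection of $G_Z$ onto $\mathcal H(\square)$. Define
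$$\bM_\square Z=\Big(\fint_\square r_\square Z,\ \fint_\square A\,r_\square Z\Big).$$
Then $\bM_\square Z\cdot\ov{Z'}=\fint r_\square Z\cdot\ov{G_{Z'}}=\fint r_\square Z\cdot\ov{r_\square Z'}$. So $\bM_\square$ is Hermitian and $0\le\bM_\square\le C$.

Denote its blocks by $\bM^{ij}_\square$. The solution in $\square$ with affine boundary values $\xi X$ has a gradient with mean $\xi$ and norm $\lesssim|\xi|$. Pairing it with the constant $\xi$ shows that $\|r_\square(\xi,0)\|_\square\gtrsim|\xi|$, that is, $\bM^{11}_\square\ge c>0$. Hence
$$A_\square:=\bM^{21}_\square(\bM^{11}_\square)^{-1}$$
is bounded. Since $A_\square^*=(\bM_\square^{11})^{-1}\bM_\square^{12}$, the vector $Z_\zeta=(-A_\square^*\zeta,\zeta)$ satisfies
\begin{equation}\label{Zz}
G_{Z_\zeta}=(A-A_\square)^*\zeta,\qquad\fint_\square r_\square Z_\zeta=0.
\end{equation}

\emph{Step 2: the packing condition.} Let $\square'$ run over the dyadic children of $\square$. Since $\mathcal H(\square)\subset\bigoplus\mathcal H(\square')$, Pythagoras' theorem gives
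$$\avg_{\square'}\|r_{\square'}Z-r_\square Z\|_{\square'}^2=\mathbf D_\square Z\cdot\ov Z,\qquad\mathbf D_\square:=\avg_{\square'}\bM_{\square'}-\bM_\square.$$
In particular $\mathbf D_\square\ge0$. Using Hilbert--Schmidt norms, put
$$e(\square)^2=\tr\mathbf D_\square+\avg_{\square'}|\bM_{\square'}-\bM_\square|^2,\qquad b(\square)=\tr\bM_\square+|\bM_\square|^2.$$
Then
\begin{equation}\label{bell}
\avg_{\square'}b(\square')-b(\square)=e(\square)^2+2\tr(\bM_\square\mathbf D_\square)\ge e(\square)^2.
\end{equation}
Let $d_j(\square)^2$ be the average of $e^2$ over the descendants of $\square$ of generation $j\ge0$, and let $\kappa(\square)=\sum_j2^{-j}d_j(\square)$.

Because $A$ does not depend on $t$, all these quantities depend only on the base $R\subset\rn$ of $\square=R\times I$. Since $b$ is bounded, telescoping \eqref{bell} gives $\sum e(R')^2|R'|\lesssim|R|$, where $R'$ runs over all dyadic descendants of $R$, including $R$. The same bound follows for each $d_j$, uniformly in $j$. Thus
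\begin{equation}\label{pack}
\sum_{R'\subset R}\kappa(R')^2|R'|\lesssim|R|.
\end{equation}

By the one-third trick there are $3^n$ dyadic grids such that every cube of $\rn$ lies in a cube of comparable size from one of them. For $Q\in\D$ choose such a cube $R_Q\supset20Q$. Let $\square_Q=R_Q\times I_Q$ with $I_Q$ centered at $0$, and set
$$A_Q=A_{\square_Q},\qquad\alpha_Q=\kappa(R_Q).$$
The map $Q\mapsto R_Q$ has bounded multiplicity, so $\alpha$ is a Carleson sequence by \eqref{pack}. From now on we normalize $\ell(Q)=1$ and write $\square=\square_Q$.

\emph{Step 3: the projections are almost affine.} Fix $Z$. Let $r^j$ be equal to $r_{\square'}Z$ on each descendant $\square'$ of generation $j$, and let $\EE_j$ denote averaging over these descendants. By the definition of $e$, both $\|r^{i+1}-r^i\|_\square$ and $\|\EE_{i+1}r^{i+1}-\EE_ir^i\|_\square$ are at most $d_i|Z|$. Therefore
\begin{equation}\label{rj}
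\|r^j-r^0\|_\square+\|\EE_jr^0-\EE_0r^0\|_\square\le3|Z|\sum_{i<j}d_i.
\end{equation}

For $y\in W^{1,2}(\square)$ with mean zero we have the multiscale Poincar\'e inequality \cite{AKM}
$$\|y\|_\square\lesssim\sum_{j\ge0}2^{-j}\|\EE_j\nabla y\|_\square.$$
To see it, solve the Neumann problem $-\Delta\psi=y$ by cosine series, so that $\|\nabla\psi\|_{W^{1,2}}\lesssim\|y\|_2$. In $\|y\|_2^2=\iint\nabla y\cdot\ov{\nabla\psi}$, expand $\nabla\psi$ into the differences $(\EE_j-\EE_{j-1})\nabla\psi$, with $\EE_{-1}=0$. These have norm $\lesssim2^{-j}\|y\|_2$ by Poincar\'e's inequality.

Write $r^0=\nabla w$ and $\xi=\fint_\square\nabla w$, and normalize $w$ so that $w-\xi X$ has mean zero. Then \eqref{rj} gives
\begin{equation}\label{aff}
\|w-\xi X\|_\square\lesssim\alpha_Q|Z|.
\end{equation}

\emph{Step 4: proof of (i).} Take $Z=Z_\zeta$ with $|\zeta|=1$. Then $\xi=0$ by \eqref{Zz}. The set $O$ is at distance at least $1$ from $\partial\square$, so \eqref{aff} and \eqref{cacc} give $\|r^0\|_{L^2(O)}\lesssim\alpha_Q$. By \eqref{rj},
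$$\|r^j\|_{L^2(O)}\lesssim\alpha_Q+\sum_{i<j}d_i.$$
Choose $j_0=j_0(\delta)$ so that the cubes of generation $j_0$ have diameter less than $\delta$. Write $\varphi=\sum_{j\ge j_0}\varphi_j$, where $\varphi_{j_0}=\EE_{j_0}\varphi$ and $\varphi_j=(\EE_j-\EE_{j-1})\varphi$ for $j>j_0$. Each $\varphi_j$ is constant on the cubes of generation $j$, vanishes outside $O$, and is bounded by $C_\delta2^{-j}\|\varphi\|_{C^1}$. On each cube $\square'$ of generation $j$ where $\varphi_j\ne0$, we have $\nabla v\in\mathcal H(\square')$. Hence, by \eqref{Zz},
$$\iint\varphi_j(A-A_Q)\nabla v\cdot\ov\zeta=\iint\varphi_j\nabla v\cdot\ov{G_{Z_\zeta}}=\iint\varphi_j\nabla v\cdot\ov{r^j}.$$
Since $\sum_j2^{-j}(\alpha_Q+\sum_{i<j}d_i)\lesssim\alpha_Q$, this proves (i).

\emph{Step 5: proof of (ii) and (iii).} Given $\xi\in V$, take $Z=((\bM_\square^{11})^{-1}\xi,0)$ in Step 3. We obtain a solution $w_\xi=\xi X+\chi_\xi$ in $\square$ with
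$$\|\nabla w_\xi\|_\square\lesssim|\xi|,\qquad\|\chi_\xi\|_\square\lesssim\alpha_Q|\xi|.$$
Let $\varphi$ be a fixed bump function in the interior of $W_Q$ with $\iint\varphi=1$. Then $\iint\varphi\nabla w_\xi=\xi+O(\alpha_Q|\xi|)$. If $Q'$ is adjacent to $Q$, we may apply (i) to $\varphi$ and $w_\xi$ for both cubes. This yields $|A_Q-A_{Q'}|\lesssim\alpha_Q+\alpha_{Q'}$.

Next let $\varphi$ be a $\CC^m$-valued test function in the interior of $W_Q$. Write $\nabla\varphi=\sum\varphi_i\xi_i$ in a basis of $V$, and put $\varphi^\sharp=\varphi+\sum\varphi_i\chi_{\xi_i}$. Let $\simeq$ denote equality up to $O_\varphi(\alpha_Q)$. In $L^2$ we have $\varphi^\sharp\simeq\varphi$ and $\nabla\varphi^\sharp\simeq\sum\varphi_i\nabla w_{\xi_i}$. Therefore
\begin{align*}
\iint A\nabla\varphi^\sharp\cdot\ov{\nabla\varphi^\sharp}
&\simeq\sum_i\iint\varphi_iA\nabla w_{\xi_i}\cdot\ov{\nabla\varphi^\sharp}\\
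&\simeq\sum_i\iint\varphi_iA\nabla w_{\xi_i}\cdot\ov{\nabla\varphi}
\simeq\iint A_Q\nabla\varphi\cdot\ov{\nabla\varphi}.
\end{align*}
In the second step we tested the equation for $w_{\xi_i}$ with $\ov{\varphi_i}(\varphi^\sharp-\varphi)$. In the third we used (i) and then integrated $\nabla\chi_{\xi_i}$ by parts. Likewise $\iint\nabla\varphi^\sharp\cdot\ov{\nabla\varphi}\simeq\|\nabla\varphi\|_2^2$, so $\|\nabla\varphi^\sharp\|_2^2\ge\|\nabla\varphi\|_2^2-C_\varphi\alpha_Q$. By \eqref{ell},
$$\re\iint A_Q\nabla\varphi\cdot\ov{\nabla\varphi}\ge\lambda\|\nabla\varphi\|_2^2-C_\varphi\alpha_Q.$$
Take $\varphi=k^{-1}e^{ik\omega\cdot X}\theta(X)\,a$, where $|a|=|\omega|=1$ and $\theta$ is a bump function with $\|\theta\|_2=1$. Then
$$\re A_Q(a\otimes\omega)\cdot\ov{a\otimes\omega}\ge\lambda-C/k-C_k\alpha_Q.$$
Fixing $k$ large, we get (iii) whenever $\alpha_Q\le c_0$, for some $c_0=c_0(n,m,\lambda)>0$.

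If $\alpha_Q>c_0$, replace $A_Q$ by the identity. The estimates already proved are then trivial whenever they involve $Q$. Finally, replace $\alpha_Q$ by the maximum of $\alpha_{Q'}$ over the cubes adjacent to $Q$. This is still a Carleson sequence, and (ii) holds.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Denote the right side of \eqref{keyeq} by $\mathcal R(H)$, and use the same notation for $\CC^m$-valued functions. Let $\hat A=\sum\phi_QA_Q$. By (ii), $t|\nabla\hat A|\lesssim\alpha_Q$ on $W_Q^1$. By (iii), the $m\times m$ block $\hat a$ of $\hat A$ corresponding to two $t$-derivatives has a bounded inverse. Hence multiplying $H$ by entries of $\hat A$ or $\hat a^{-1}$, or their conjugates, increases $\mathcal R(H)$ by at most a constant factor.

Apply (i) to the components of $\phi_Q\ov H$ when $Q\notin\B(v)$, and the Cauchy--Schwarz inequality when $Q\in\B(v)$. We obtain
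\begin{equation}\label{k1}
\Big|\iint(A-\hat A)\nabla v\cdot\ov H\Big|\lesssim\mathcal R(H).
\end{equation}
It therefore suffices to show that $|\iint\partial_jv\cdot\ov h|\lesssim\mathcal R(h)$ for $h\in C_0^\infty(\reu;\CC^m)$ and $1\le j\le n+1$.

For $j\le n$, the identity $\iint\partial_jv\cdot\partial_t(t\ov h)=\iint\partial_tv\cdot\partial_j(t\ov h)$ gives
\begin{equation}\label{k2}
\Big|\iint\partial_jv\cdot\ov h\Big|\le2\iint|\nabla v|\,t|\nabla h|\lesssim\mathcal R(h).
\end{equation}
For $j=n+1$, let $k=(\hat a^*)^{-1}h$. In the sum $\sum_Q\iint A\nabla v\cdot\ov{\nabla(\phi_Qtk)}$ only the cubes of $\B(v)$ contribute, so
$$\iint A\nabla v\cdot\ov{\nabla(tk)}=O(\mathcal R(h)).$$
Since $\nabla(tk)=k\otimes e_{n+1}+t\nabla k$, it follows from \eqref{k1} that $\iint\hat A\nabla v\cdot\ov{k\otimes e_{n+1}}=O(\mathcal R(h))$. The part of this integral containing $\partial_tv$ is exactly $\iint\partial_tv\cdot\ov h$. The remaining terms are covered by \eqref{k2}.
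\end{proof}

\section{Square function estimates for solutions in $\reu$}\label{sSq}

We begin with a local form of the known $L^2$ estimate for constant coefficients.

\begin{lemma}\label{const}
Let $A_0$ be a constant matrix satisfying Proposition~\ref{hom}(iii). Let $Q$ be a cube of side $\ell$, let $0\le s\le\ell/2$, and put $B=4Q\times(s,3\ell)$. If $y,G$ are smooth on $\ov B$ and $-\dv A_0\nabla y=\dv G$, then
$$\iint_{2Q\times(s,2\ell)}(t-s)|\nabla y|^2\lesssim\int_{4Q}|y(x,s)|^2dx+\frac1\ell\iint_B|y|^2+\ell\iint_B|G|^2.$$
\end{lemma}

\begin{proof}
Let $\ell=1$ and shift $s$ to $0$. By Plancherel's theorem, $A_0$ satisfies G\aa rding's inequality. Take a cut-off $\chi$ equal to $1$ on the region on the left and vanishing near the top and the sides of $B$. Write $\chi y=y_1+y_2$, where $y_1$ is the weak solution for $A_0$ with datum $f=(\chi y)(\cdot,0)$. For $\Phi\in C_0^\infty(\reu)$,
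$$\iint A_0\nabla(\chi y)\cdot\ov{\nabla\Phi}=\iint-G\cdot\ov{\nabla(\chi\Phi)}+A_0(y\otimes\nabla\chi)\cdot\ov{\nabla\Phi}-A_0\nabla y\cdot\ov{\Phi\otimes\nabla\chi}.$$
Integrate the last term by parts and apply Poincar\'e's inequality in $t$ to $\Phi$. Since $y_2\in\dot W^{1,2}_0$, we get $\|\nabla y_2\|_2\lesssim\|y\|_{L^2(B)}+\|G\|_{L^2(B)}$.

It remains to prove $\iint t|\nabla y_1|^2\lesssim\|f\|_2^2$. The map $f\mapsto y_1$ commutes with Fourier multipliers in $x$. By orthogonality we may assume that $\hat f$ is supported where $|\xi|\approx2^j$. The energy estimate in $\{t>\tau\}$ shows that $J(\tau)=\iint_{t>\tau}|\nabla y_1|^2$ satisfies
$$J(\tau)\lesssim\|y_1(\cdot,\tau)\|_{\dot H^{1/2}}^2\lesssim-2^{-j}J'(\tau).$$
Hence $\iint t|\nabla y_1|^2=\int_0^\infty J\lesssim2^{-j}J(0)\lesssim\|f\|_2^2$.
\end{proof}

\begin{proposition}\label{saw}
Let $R\in\D$, and let $v\in W^{1,2}(\reu)$ have compact support in $2R\times(0,2\ell(R))$. Suppose that $m_Q(v)+\beta_Q(v)\lesssim1$ for all $Q$, and that $\sum_{Q\in\B(v)}|Q|\lesssim|R|$. Then
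$$J:=\iint t|\nabla v|^2\lesssim|R|.$$
\end{proposition}

\begin{proof}
Let $k\ge3$ be an integer to be chosen and let $\eps=2^{-k}$. Only the constants written $C_k$ depend on $k$. We shall estimate the increments of $v$ across $k$ generations from above and from below.

Put
$$\beta(x,t)=t\Big(\fint_{\Delta(x,100t)\times(t/100,100t)}|\nabla v|^2\Big)^{1/2},\qquad U=\sum_Q\phi_Qv_Q,\quad v_Q=\fint_{W_Q}v.$$
Then $\beta+|U|\lesssim1$ and $\iint\beta^2\,\frac{dx\,dt}t\approx J<\infty$. On $W^*=\Delta(x,10t)\times(t/4,4t)$, Poincar\'e's inequality gives
\begin{equation}\label{U}
t\sup_{W^*}|\nabla U|+\Big(\fint_{W^*}|v-U|^2\Big)^{1/2}\lesssim\beta(x,t).
\end{equation}
Define $D(x,t)=U(x,t)-U(x,\eps t)$ and $I=\iint|D|^2\,\frac{dx\,dt}t$, which is finite.

\emph{Step 1: we have}
\begin{equation}\label{up}
I\lesssim J+C_k|R|.
\end{equation}
The function $U$ has compact support in $\reu$ and $dt/t$ is dilation invariant. Hence
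$$I=2\re\iint D\cdot\ov U\,\frac{dx\,dt}t=2\re\iint\partial_sU\cdot\ov h\,dx\,ds,\qquad h(x,s)=\int_s^{s/\eps}U(x,t)\frac{dt}t.$$
Here $h\in C_0^\infty(\reu)$, $|h|\lesssim k$ and $s\,\partial_sh(x,s)=D(x,s/\eps)$. Let $c_Q=\sup_{W_Q^1}s|\nabla h|$. By \eqref{U}, for every $(x,s)\in W_Q$,
$$c_Q\lesssim|D(x,s/\eps)|+\beta(x,s)+\beta(x,s/\eps)+\int_{s/4}^\infty\frac st\,\beta(x,t)\,\frac{dt}t.$$
Hardy's inequality gives $\sum|Q|c_Q^2\lesssim I+J$.

After an integration by parts, \eqref{U} shows that replacing $\partial_sU$ by $\partial_sv$ in the formula for $I$ costs at most $CJ^{1/2}(\sum|Q|c_Q^2)^{1/2}$. Also $\sum\tilde\alpha_Q^2|Q|\lesssim|R|$, where the sum is over the cubes with $\beta_Q(v)\ne0$. Proposition~\ref{key} now yields
$$I\lesssim k\,J^{1/2}|R|^{1/2}+J^{1/2}(I+J)^{1/2},$$
and \eqref{up} follows.

\emph{Step 2: we have}
\begin{equation}\label{low}
(k-1)J\lesssim I+J+C_k|R|.
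\end{equation}
For $Q\in\D$ write $\ell=\ell(Q)$ and $s=\eps\ell$, and set
$$J_Q=\iint_{Q\times(2s,\ell]}t|\nabla v|^2,\qquad B_Q=5Q\times(s/2,4\ell).$$
Then $\sum_QJ_Q=(k-1)J$, and always $J_Q\lesssim k|Q|$. If $v$ is not a solution in $B_Q$, then $B_Q$ meets $W_{Q'}$ for some $Q'\in\B(v)$. Such cubes $Q$ contribute at most $C_k\sum_{Q'\in\B(v)}|Q'|\le C_k|R|$.

Suppose that $v$ is a solution in $B_Q$. Let $\rho$ be a standard mollifier in $\ree$ supported in the ball of radius $s/8$, and put $y=\rho*v-v_Q$. In $B=4Q\times(s,3\ell)$ we have
$$-\dv A_Q\nabla y=\dv G,\qquad G=\rho*\big((A-A_Q)\nabla v\big).$$
By Proposition~\ref{hom}(i) and $\beta\lesssim1$, we have $|G|\le C_k\alpha_Q/\ell$ in $B$. So the last term in Lemma~\ref{const} is at most $C_k\alpha_Q^2|Q|$.

For $x\in4Q$ and $\ell/2<t<\ell$, \eqref{U} gives
$$|y(x,s)|\lesssim|D(x,t)|+\beta(x,t)+\beta(x,\eps t).$$
Hardy's inequality in $t$, followed by Poincar\'e's inequality on $4Q\times(\ell/2,3\ell)$, gives
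$$\iint_B|y|^2\lesssim\iint_{B_Q}t^2|\nabla v|^2.$$
To return from $y$ to $v$, let $Q'\subset Q$ with $\ell(Q')\ge4s$. Caccioppoli's inequality for $v$, the estimate $\|v-\rho*v\|_{L^2(W^1_{Q'})}\lesssim s\|\nabla v\|_{L^2(W^2_{Q'})}$, and Poincar\'e's inequality for $y$ show that
$$\iint_{W_{Q'}}t|\nabla v|^2\lesssim\iint_{W_{Q'}^1}(t-s)|\nabla y|^2+\iint_{W_{Q'}^2}\frac{s^2}t|\nabla v|^2.$$
Summing over $Q'$ and applying Lemma~\ref{const}, we arrive at
\begin{multline*}
J_Q\lesssim\int_{4Q}\int_{\ell/2}^\ell\big(|D(x,t)|^2+\beta(x,t)^2+\beta(x,\eps t)^2\big)\frac{dt}t\,dx\\
+\iint_{B_Q}\Big(\frac t\ell+\frac{s^2}{t^2}\Big)\,t|\nabla v|^2+C_k\alpha_Q^2|Q|.
\end{multline*}
Now sum over the $Q$ with $J_Q\ne0$. The first terms add up to $\lesssim I+J$. The second terms add up to $\lesssim J$, since $\sum_Q(t/\ell+s^2/t^2)1_{B_Q}\lesssim1$ by two geometric series. The cubes in question lie in $C_kR$, so the last terms add up to at most $C_k|R|$. This proves \eqref{low}.

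Together, \eqref{up} and \eqref{low} give $(k-1)J\le CJ+C_k|R|$ with $C$ independent of $k$. Take $k>C+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{SN}]
We verify \eqref{tree} for $a=m(u)$ and $b=\beta(u)$. We may take $\tau=1$. It suffices to treat the finite family $\T$ of cubes in $\T(R,1)$ whose side exceeds a fixed positive number. Let $R_i$ be the maximal subcubes of $R$ not in $\T$, and let $v=u\sum_{Q\in\T}\phi_Q$. By \eqref{cacc}, $m_Q(v)+\beta_Q(v)\lesssim1$ for all $Q$.

Let $\partial\T$ consist of the cubes adjacent both to a cube in $\T$ and to a cube not in $\T$. If $Q\notin\partial\T$, then $v=u$ or $v=0$ on $W_Q^2$, so $\B(v)\subset\partial\T$. Each $Q\in\partial\T$ is adjacent both to a cube contained in $R'$ and to one not contained in $R'$, where $R'$ is $R$ or one of the $R_i$. Then $\ell(Q)\le2\ell(R')$, and $Q$ is within $C\ell(Q)$ of $\partial R'$. For a given $R'$ these cubes have total measure $\lesssim|R'|$. Hence $\sum_{\partial\T}|Q|\lesssim|R|$, and Proposition~\ref{saw} gives
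$$\sum_{Q\in\T}\beta_Q(u)^2|Q|\lesssim\iint t|\nabla v|^2+\sum_{Q\in\partial\T}|Q|\lesssim|R|.$$
This is \eqref{tree}. It contains the Carleson measure estimate. The $L^p$ estimate follows from Lemma~\ref{gl} and \eqref{aper}.
\end{proof}

Lemma~\ref{gl} also gives the local bound
\begin{equation}\label{locSN}
\|\Sq_{Q_0}\beta(u)\|_p\lesssim\|\Nd_{Q_0}m(u)\|_p,\qquad Q_0\in\D,\quad0<p<\infty.
\end{equation}

\section{From the boundary estimate to the non-tangential estimates}\label{sNT}

We treat the two problems together. Let $\sigma\in\{0,1\}$, and write $\nabla^0f=f$, $\nabla^1f=\nabla f$. We say that $H(L,\sigma,p)$ holds if
$$|\langle\partial_\nu Pf,g\rangle|\le C_0\|\nabla^\sigma f\|_p\|\nabla^{1-\sigma}g\|_{p'}\qquad\text{for all }f,g\in C_0^\infty(\rn).$$
This condition is invariant under translations and dilations. By \eqref{green} it is equivalent to $H(L^*,1-\sigma,p')$. Assertion (c) is $H(L,1,p)$. In this section and the next, constants may also depend on $C_0$.

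\begin{theorem}\label{NT}
If $1<p<\infty$ and $H(L,\sigma,p)$ holds, then $\|\N(\nabla^\sigma Pf)\|_p\lesssim\|\nabla^\sigma f\|_p$ for all $f\in C_0^\infty(\rn)$.
\end{theorem}

The proof takes four lemmas. For a distribution $h$ on an open set $\Omega\subset\rn$, put
$$\|h\|_{*,\Omega}=\sup\big\{|\langle h,\psi\rangle|:\ \psi\in C_0^\infty(\Omega),\ \|\nabla\psi\|_\infty\le1\big\}.$$

\begin{lemma}\label{UC}
Let $\Omega'\Subset\Omega\subset\rn$ be bounded open sets, let $0<\tau'<\tau$, and let $\eta>0$. There is a constant $C$, depending only on these data and on $m,\lambda$, such that every solution $v\in W^{1,2}(\Omega\times(0,\tau))$ with zero trace on $\Omega$ satisfies
$$\|\nabla v\|_{L^2(\Omega'\times(0,\tau'))}\le\eta\|\nabla v\|_{L^2(\Omega\times(0,\tau))}+C\|\partial_\nu v\|_{*,\Omega}.$$
\end{lemma}

\begin{proof}
Otherwise there are operators $L_k$ satisfying \eqref{ell} and corresponding solutions $v_k$ with $\|\nabla v_k\|_{L^2(\Omega\times(0,\tau))}=1$, for which the left side exceeds $\eta$ and $h_k=\partial_\nu v_k$ has $\|h_k\|_{*,\Omega}\to0$. The $h_k$ are bounded in $H^{-1/2}_{loc}(\Omega)$, so $h_k\to0$ in $H^{-1}_{loc}(\Omega)$ by compactness.

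Extend $v_k$ by zero to $t<0$. Then $L_kv_k=h_k\otimes\delta_{t=0}$ in $\Omega\times(-\infty,\tau)$. Along a subsequence, $v_k\to v$ strongly in $L^2_{loc}$ and weakly in $W^{1,2}_{loc}$ on this set.

Let $\theta\in C_0^\infty(-\eps,\eps)$, and let $*$ denote convolution in $t$. By $t$-independence, $L_k(\theta*v_k)=h_k\otimes\theta$, which tends to $0$ in $H^{-1}_{loc}$. Passing to the limit in Caccioppoli's inequality with a right-hand side, we find that $y=\theta*v$ satisfies \eqref{cacc} for all real $\chi\in C_0^\infty(\Omega\times(-\infty,\tau-\eps))$. The constant depends only on $\lambda$, so the same inequality holds for every $\partial_t^jy=\theta^{(j)}*v$.

Iterating on $j$ nested balls gives $\|\partial_t^jy\|_{L^2(B)}\le(Cj/r)^j\|y\|_{L^2(2B)}$ for all small balls $B$ of radius $r$. Thus $y$ is a real analytic function of $t$ with values in $L^2_{loc}(\Omega)$. It vanishes for $t<-\eps$, hence identically. Therefore $v=0$. By \eqref{cacc}, $\nabla v_k\to0$ in $L^2(\Omega'\times(0,\tau'))$, a contradiction.
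\end{proof}

\begin{lemma}\label{ext}
Let $1<s<\infty$. Suppose that $L$ and all its translates and dilates satisfy, with a uniform constant,
\begin{equation}\label{weak}
\|\partial_\nu Pf\|_{*,\Delta_5}\lesssim\|\nabla^\sigma f\|_s,\qquad f\in C_0^\infty(\Delta_1).
\end{equation}
Then, for the same $f$,
\begin{equation}\label{exteq}
\|\nabla Pf\|_{L^2(\reu\setminus T_2)}\lesssim\|\nabla^\sigma f\|_s.
\end{equation}
\end{lemma}

\begin{proof}
Let $w=Pf$ and $\mathcal X(r)=\|\nabla w\|_{L^2(\reu\setminus T_r)}$. We first show that for every integer $K\ge4$
\begin{equation}\label{decay}
\mathcal X(K)\le Ce^{-cK}\mathcal X(2)+C_K\|\partial_\nu w\|_{*,\Delta_5},
\end{equation}
with $C,c>0$ independent of $K$. Let $Y=\|w\|_{L^2((\Delta_4\setminus\Delta_3)\times(0,K))}$. Apply Poincar\'e's inequality in $t$, and then Lemma~\ref{UC} with $\Omega=\Delta_5\setminus\ov{\Delta_2}$, $\tau=K+1$ and $\eta=e^{-K}/K$. This gives
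$$Y\le e^{-K}\mathcal X(2)+C_K\|\partial_\nu w\|_{*,\Delta_5}.$$

Let $Y_j$ be the $L^2$ norm of $\nabla w$ outside $\Delta_4\times(0,j)$. For $3\le j\le K$, use \eqref{cacc} with $\chi=0$ on $\Delta_3\times(0,j-1)$ and $\chi=1$ outside $\Delta_4\times(0,j)$. Together with Poincar\'e's inequality on the slab $\Delta_4\times(j-1,j)$, this gives
$$Y_j^2\lesssim Y^2+\|w\|^2_{L^2(\Delta_4\times(j-1,j))}\lesssim Y^2+Y_{j-1}^2-Y_j^2.$$
So $Y_j^2\le\vartheta(Y_{j-1}^2+Y^2)$ with a fixed $\vartheta<1$. Since $Y_2\le\mathcal X(2)$ and $\mathcal X(K)\le Y_K$, we obtain \eqref{decay}.

Now suppose that
\begin{equation}\label{ab}
\mathcal X(2)\le a\|\nabla^\sigma f\|_s+b\|\nabla f\|_\infty
\end{equation}
for all $f\in C_0^\infty(\Delta_1)$ and all translates and dilates of $L$. By the energy estimate this is true with $a=0$ and some $b<\infty$. Use a smooth partition of unity to split $f$ into $O(K^n)$ pieces $f_i\in C_0^\infty(\Delta(x_i,1/K))$, with $x_i\in\Delta_1$. By Poincar\'e's inequality, $\|\nabla^\sigma f_i\|_s\lesssim K\|\nabla^\sigma f\|_s$ and $\|\nabla f_i\|_\infty\lesssim K\|\nabla f\|_\infty$.

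Since $T(x_i,1)\subset T_2$, we may dilate each piece by $K$, apply \eqref{decay}, \eqref{weak} and \eqref{ab} to it, and sum. We recover \eqref{ab} with $(a,b)$ replaced by
$$\big(C_K+CK^Ce^{-cK}a,\ \ CK^Ce^{-cK}b\big).$$
Fix $K$ so that $CK^Ce^{-cK}\le1/2$, and iterate. In the limit, \eqref{ab} holds with $a=2C_K$ and $b=0$.
\end{proof}

By a partition of unity, \eqref{exteq} extends to $f$ supported in any fixed bounded set, with $\reu\setminus T_2$ replaced by the set of points at a fixed positive distance from $\supp f\times\{0\}$. Note also that $H(L,\sigma,p)$ implies \eqref{weak} with $s=p$. Our next aim is to get \eqref{weak} with some $s<p$. Set
$$E_z(x,r)=\Big(\fint_{T(x,r)}|\nabla z|^2\Big)^{1/2},\qquad\E_r^\sigma z(x)=\sup_{0<\rho\le r}\rho^{1-\sigma}E_z(x,\rho).$$

\begin{lemma}\label{loc}
Assume $H(L,\sigma,p)$. There is $p_1>p$ such that if $z\in W^{1,2}(T(x_0,20r))$ is a solution with a smooth trace $\phi$ on $\Delta(x_0,20r)$, then
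\begin{equation}\label{loceq}
\Big(\fint_{\Delta(x_0,r)}(\E_r^\sigma z)^{p_1}\Big)^{1/p_1}\lesssim r^{1-\sigma}\big(E_z(x_0,20r)+\|\nabla\phi\|_\infty\big).
\end{equation}
\end{lemma}

\begin{proof}
Normalize $x_0=0$ and $r=1$.

\emph{Step 1: the conormal derivative.} Suppose first that $\phi=0$ on $\Delta_4$. Let $g\in C_0^\infty(\Delta_1)$ and $w=P_*g$, and let $\chi$ be a cut-off equal to $1$ on $T_2$ and to $0$ outside $T_3$. Subtracting $0=\iint A\nabla(\chi z)\cdot\ov{\nabla w}$ from $\langle\partial_\nu z,g\rangle=\iint A\nabla z\cdot\ov{\nabla(\chi w)}$, we get
$$|\langle\partial_\nu z,g\rangle|\lesssim\iint_{T_3\setminus T_2}|\nabla z||w|+|z||\nabla w|\lesssim\|\nabla z\|_{L^2(T_3)}\|\nabla^{1-\sigma}g\|_{p'}.$$
Here we used Poincar\'e's inequality, since $z$ and $w$ vanish on $\Delta_3\setminus\Delta_2$, and then Lemma~\ref{ext} for $(L^*,1-\sigma,p')$.

In general, subtract from $z$ the solution $\phi(0)+P(\chi(\phi-\phi(0)))$, where now $\chi\in C_0^\infty(\Delta_{16})$ equals $1$ on $\Delta_{12}$. Apply $H(L,\sigma,p)$ to this solution, and the previous estimate, dilated by $3$, to the difference. By the Hahn--Banach theorem there is $h\in L^p(\rn)$ such that on $\Delta_3$
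$$\partial_\nu z=h\ \text{ if }\sigma=1,\qquad\partial_\nu z=\dv h\ \text{ if }\sigma=0,$$
and $\|h\|_p\lesssim E_z(0,20)+\|\nabla\phi\|_\infty$.

\emph{Step 2: the exponent $p$.} Let $x\in\Delta_1$ and $\rho\le1$. In both cases,
\begin{equation}\label{star}
\rho^{-n-\sigma}\|\partial_\nu z\|_{*,\Delta(x,2\rho)}\lesssim Mh(x).
\end{equation}
Subtract from $z$ the solution $\phi(x)+P(\chi(\phi-\phi(x)))$, with $\chi\in C_0^\infty(\Delta(x,3\rho))$ equal to $1$ on $\Delta(x,2\rho)$. The gradient of this solution has $L^2$ norm $\lesssim\rho^{(n+1)/2}\|\nabla\phi\|_\infty$, and its conormal derivative has $*$-norm $\lesssim\rho^{n+1}\|\nabla\phi\|_\infty$. Lemma~\ref{UC}, rescaled to $T(x,2\rho)$, then gives
$$\rho^{1-\sigma}E_z(x,\rho)\le\tfrac12(2\rho)^{1-\sigma}E_z(x,2\rho)+C\big(Mh(x)+\|\nabla\phi\|_\infty\big).$$
Iterating up to scale $1$ and using the maximal theorem, we obtain \eqref{loceq} with $p$ in place of $p_1$.

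\emph{Step 3: self-improvement.} Extend $\nabla z$ by zero outside $T_{20}$, and let
$$\omega=\big(\E_\infty^\sigma z+\|\nabla\phi\|_\infty\big)^p.$$
Let $\Delta=\Delta(y,\rho)\subset\Delta_1$ and $x,x'\in\Delta$. Since $T(x,\rho')\subset T(x',3\rho')$ for $\rho'\ge\rho$,
$$\E_\infty^\sigma z(x)\le\E_\rho^\sigma z(x)+C\E_\infty^\sigma z(x').$$
Similarly, $\rho^{1-\sigma}E_z(y,20\rho)\lesssim\E_\infty^\sigma z(x')$. Applying Step 2 on $\Delta$, we conclude that $\fint_\Delta\omega\lesssim\inf_\Delta\omega$.

So $\omega$ is an $A_1$ weight on $\Delta_1$. By the reverse H\"older inequality for such weights \cite{CF}, $\|\omega\|_{L^{1+\eps}(\Delta_1)}\lesssim\|\omega\|_{L^1(\Delta_1)}$, with $\eps>0$ depending only on $n$ and the $A_1$ constant. By Step 2, the right side is $\lesssim(E_z(0,20)+\|\nabla\phi\|_\infty)^p$. Take $p_1=p(1+\eps)$.
\end{proof}

\begin{lemma}\label{impr}
If $H(L,\sigma,p)$ holds, then \eqref{weak}, and hence \eqref{exteq}, holds for some $s\in(1,p)$.
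\end{lemma}

\begin{proof}
Let $\psi\in C_0^\infty(\Delta_5)$ with $\|\nabla\psi\|_\infty\le1$, and let $z=P_*\psi$, so that $\|\nabla z\|_2\lesssim1$. Lemma~\ref{loc} for $(L^*,1-\sigma,p')$ gives a finite exponent $s'>p'$ such that
$$\|\E_{16}^{1-\sigma}z\|_{L^{s'}(\Delta_{16})}\lesssim1.$$
By \eqref{green} we must show that $|\langle\partial_\nu z,f\rangle|\lesssim\|\nabla^\sigma f\|_s$ for $f\in C_0^\infty(\Delta_1)$.

If $\sigma=0$, this follows from \eqref{triv}, because $[\nabla z](x,\eps)\lesssim\E^1_{16}z(x)$. If $\sigma=1$, Poincar\'e's inequality in $t$ gives $m_Q(z)\lesssim\E_{16}^0z(x)+1$ for $x\in Q$ and $\ell(Q)\le8$. The cubes of the family $\mathcal F$ in Theorem~\ref{rel} lie in the $2^n$ dyadic cubes of side $8$ with a vertex at the origin. So the claim follows from \eqref{locrel} and \eqref{locSN}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{NT}]
Let $u=Pf$. By hypothesis, $\partial_\nu u=h$ if $\sigma=1$, and $\partial_\nu u=\dv h$ if $\sigma=0$, where $\|h\|_p\lesssim\|\nabla^\sigma f\|_p$. With $s<p$ from Lemma~\ref{impr}, we shall prove that
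\begin{equation}\label{pt}
\N(\nabla^\sigma u)(x)\lesssim\mu:=M(|\nabla^\sigma f|^s)(x)^{1/s}+Mh(x).
\end{equation}
The theorem then follows from the maximal theorem.

Fix $x$. For $r>0$ let $\chi_r\in C_0^\infty(\Delta(x,8r))$ be a standard cut-off equal to $1$ on $\Delta(x,4r)$, and put
$$c_r=\sigma\fint_{\Delta(x,8r)}f,\qquad f_r=\chi_r(f-c_r),\qquad z_r=u-c_r-Pf_r.$$
The solution $z_r$ vanishes on $\Delta(x,4r)$. By Poincar\'e's inequality, $\|\nabla^\sigma f_r\|_s\lesssim r^{n/s}\mu$ and $|c_r-c_{2r}|\lesssim\sigma r\mu$. By \eqref{weak} for $Pf_r$, and as in \eqref{star} for $u$,
$$r^{-n-\sigma}\|\partial_\nu z_r\|_{*,\Delta(x,2r)}\lesssim\mu.$$
Lemma~\ref{UC} therefore gives
$$E_{z_r}(x,r)\le\tfrac12E_{z_r}(x,2r)+Cr^{\sigma-1}\mu.$$
Up to an additive constant,
$$z_r-z_{2r}=P\big((c_r-c_{2r})\chi_r\big)+P\big((\chi_{2r}-\chi_r)(f-c_{2r})\big).$$
Use the energy estimate for the first term. For the second, whose datum vanishes on $\Delta(x,4r)$, use \eqref{exteq}. We get $E_{z_r-z_{2r}}(x,2r)\lesssim r^{\sigma-1}\mu$. Thus $\gamma(r)=r^{1-\sigma}E_{z_r}(x,r)$ satisfies
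$$\gamma(r)\le\tfrac12\gamma(2r)+C\mu.$$
For large $r$ we have $z_r=P(c_r\chi_r)-c_r$, so $\gamma(r)\lesssim r^{-\sigma}|c_r|\to0$. It follows that $\gamma(r)\lesssim\mu$ for all $r$.

Now let $r=2t$, so that $W(x,t)\subset T(x,r)$. Then $[\nabla^\sigma z_r](x,t)\lesssim\gamma(r)$, by Poincar\'e's inequality in $t$ if $\sigma=0$. Also $[\nabla^\sigma Pf_r](x,t)\lesssim\mu$ by \eqref{exteq}. For $\sigma=0$ we combine the latter with Poincar\'e's inequality on $T(x,10r)\setminus(\Delta(x,9r)\times(0,r/8])$, since $Pf_r$ vanishes on the bottom of this region. As $\nabla^\sigma u=\nabla^\sigma z_r+\nabla^\sigma Pf_r$, we have proved \eqref{pt}.
\end{proof}

\section{Well-posedness. Proof of Theorem~\ref{main}}\label{sWP}

\begin{proposition}\label{wp}
Assume $H(L,\sigma,p)$. Then $(D_p)$ is well-posed for $L$ if $\sigma=0$, and $(R_p)$ is well-posed for $L$ if $\sigma=1$.
\end{proposition}

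\begin{proof}
\emph{Existence.} If $f\in C_0^\infty$, then $Pf=F+v$ with $F$ smooth and $v/t\in L^2(\reu)$. Hence $\sum_{j\ge0}\int\sup_{t\approx2^{-j}}[v](x,t)^2dx<\infty$, and \eqref{bv} holds for $Pf$. Moreover, for any $u$, Poincar\'e's inequality along the chain $W(x,2^{-j}t)$ shows that at every point where \eqref{bv} holds,
\begin{equation}\label{chain}
[u-f(x)](x,t)\lesssim t\,\N(\nabla u)(x).
\end{equation}

Given a general datum $f$, choose $f_j\in C_0^\infty$ with $\nabla^\sigma f_j\to\nabla^\sigma f$ in $L^p$. If $\sigma=1$, choose also constants $c_j$ with $f_j+c_j\to f$ in $L^p_{loc}$; otherwise put $c_j=0$. By Theorem~\ref{NT}, and \eqref{chain} if $\sigma=1$, the functions $Pf_j+c_j$ converge in $W^{1,2}_{loc}(\reu)$ to a solution $u$ obeying \eqref{est}. The limit satisfies \eqref{bv}: for $\sigma=0$ by the usual consequence of a maximal inequality, and for $\sigma=1$ because \eqref{chain} passes to the limit.

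\emph{Uniqueness.} We test against a solution of the adjoint equation, as in \cite{AE1}. Let $u$ be a solution with $\Lambda:=\N(\nabla^\sigma u)\in L^p$ that satisfies \eqref{bv} with $f=0$. By \eqref{chain}, $[u](x,t)\lesssim t^\sigma\Lambda(x)$ in both cases. We claim that
\begin{equation}\label{fin}
\|\nabla u\|_{L^2(T_1)}\lesssim\|\Lambda\|_p.
\end{equation}

Take $G\in C_0^\infty(T_1;V)$ with $\|G\|_2=1$, and let $z\in\dot W^{1,2}_0$ solve $L^*z=-\dv G$. Then $\|\nabla z\|_2\lesssim1$. Let $\theta\in C_0^\infty(\reu)$ be real and equal to $1$ near $\supp G$. Test the equation for $z$ with $\theta u$ and the equation for $u$ with $\theta z$, and subtract. Then average over the regions $W'(x,t)=\Delta(x,t/2)\times(3t/4,5t/4)$, using Caccioppoli's inequality for $u$ and Poincar\'e's inequality in $t$ for $z$. The result is
\begin{align*}
\Big|\iint\nabla u\cdot\ov G\Big|&\lesssim\iint|\nabla\theta|\big(|u||\nabla z|+|\nabla u||z|\big)\\
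&\lesssim\iint\Big(\sup_{W'(x,t)}|\nabla\theta|\Big)\,\big(t^{-\sigma}[u](x,t)\big)\,\big(t^\sigma E_z(x,2t)\big)\,dx\,dt.
\end{align*}
Choose $\theta=\chi(x,t)\,\eta(t/\eps)$. Here $\chi=1$ on $T_2$ and $\chi=0$ outside $T_3$, while $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty)$.

The term containing $\eta'$ is bounded by an average over $t\approx\eps$ of
$$\int_{\Delta_4}\big(t^{-\sigma}[u](x,t)\big)\big(t^\sigma E_z(x,2t)\big)\,dx.$$
The first factor is dominated by $\Lambda\in L^p$. The second is dominated by a function in $L^{p'}(\Delta_4)$, by Lemma~\ref{loc} for $(L^*,1-\sigma,p')$, since $z$ is a solution near the boundary. If $\sigma=0$, the first factor tends to $0$ a.e. If $\sigma=1$, the second tends to $0$ in measure, because $\int t^2E_z(x,2t)^2dx\lesssim t$. So this term vanishes as $\eps\to0$.

In the term containing $\nabla\chi$, the point $(x,t)$ stays in a fixed bounded set. Where $t\ge1/100$ we have $E_z(x,2t)\lesssim1$. Where $t<1/100$ we have $x\in\Delta_4\setminus\Delta_{3/2}$. There Lemma~\ref{loc} with $r=1/50$ bounds $t^\sigma E_z(x,2t)$ in $L^{p'}$ by a constant independent of $G$ and $t$. This term is therefore $\lesssim\|\Lambda\|_p$, and \eqref{fin} follows.

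By dilation, $u\in W^{1,2}(T_r)$ and $r^{1-\sigma}E_u(0,r)\lesssim r^{-n/p}\|\Lambda\|_p$ for every $r$. The trace of $u$ is zero by \eqref{bv}. Lemma~\ref{loc} now gives
$$\|\E_r^\sigma u\|_{L^{p_1}(\Delta_r)}\lesssim r^{n/p_1-n/p}\|\Lambda\|_p\longrightarrow0\qquad\text{as }r\to\infty.$$
Hence $\nabla u=0$, and so $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Theorem~\ref{SN} gives (a)$\Rightarrow$(b), and Theorem~\ref{rel} gives (b)$\Rightarrow$(c). Assertion (c) is equivalent to each of $H(L,1,p)$ and $H(L^*,0,p')$, so it implies (e) and (f) by Proposition~\ref{wp}. The implications (e)$\Rightarrow$(a) and (f)$\Rightarrow$(d) are part of the definitions. Finally, (d)$\Rightarrow$(c) by \eqref{triv}.
\end{proof}

\section{Proof of Corollary~\ref{cor} and further remarks}

\begin{proof}[Proof of Corollary~\ref{cor}]
The weak solution of \cite{HKMP2} coincides with ours. Indeed, $Pf$ has trace $f$, and both $\nabla Pf$ and $(1+|X|)^{-1}Pf$ belong to $L^2(\reu)$; these properties characterize their solution. The pointwise non-tangential maximal function used there dominates $\N$ in $L^{p'}$ norm. So Theorem~\ref{SN}, applied in each half-space, shows that the square function bound in their assertion (a) follows from the non-tangential bound. Their theorem gives the remaining conclusions.
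\end{proof}

\begin{remark}
The substitution $(x,t)\mapsto(x,t-\psi(x))$ preserves $t$-independence and \eqref{ell}, with a new $\lambda$. Theorems~\ref{main} and \ref{SN} therefore hold above the graph of any Lipschitz function $\psi$.
\end{remark}

\begin{remark}
The solution of the Kato square root problem \cite{AHLMT}, on which \cite{HKMP1,HKMP2,AM2} rely, has not been used. In fact Theorem~\ref{rel} contains it. If $L=-\partial_t^2+L_\|$ and $p=2$, then (b) is the standard quadratic estimate for the maximal accretive operator $L_\|^*$, while (c) reads $\|\sqrt{L_\|}f\|_2\lesssim\|\nabla f\|_2$. The role of the Carleson measure estimate of \cite{AHLMT} is played here by \eqref{pack}.
\end{remark}

\begin{remark}
We make no assertion about layer potential representations beyond Corollary~\ref{cor}, nor about data in Hardy spaces or $BMO$.
\end{remark}

\end{document}
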